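\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\restate[3]{\smallskip\noindent\textbf{#1 #2. }\emph{#3}\smallskip}
\def\T{\mathbb T}
\def\M{\mathcal M}
\def\Sym{\operatorname{S}}
\def\per{\operatorname{per}}
\def\trrk{\operatorname{rk}_{\mathrm{tr}}}
\def\frk{\operatorname{rk}_{\mathrm{fc}}}
\def\up{\operatorname{up}}
\def\NC{\mathsf{NC}^1}
\def\TC{\mathsf{TC}^0}

\title[Distance oracles through tropical ranks]{Optimal distance oracles for bounded treewidth\\[2mm] through ranks of tropical products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that weighted digraphs of bounded treewidth have exact distance oracles of linear size and constant query time. This removes the inverse Ackermann factor from the bound of Chaudhuri and Zaroliagis. The proof is an induction on the size of tropical matrices, governed by the rank of their products. The same induction places the iterated product of tropical matrices of fixed size in $\NC$.
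\end{abstract}

\maketitle

\section*{Introduction}

A tropical matrix has its entries in the semiring $\T=\mathbb R\cup\{-\infty\}$, whose sum is the maximum and whose product is the ordinary sum. The entries of a product of such matrices are the weights of heaviest walks in a layered digraph. Long products of matrices of one fixed size therefore arise whenever a dynamic program passes a bounded number of values from stage to stage. This happens in weighted automata, in Viterbi decoding, and in optimization on graphs of bounded treewidth.

An exact \emph{distance oracle} is a data structure that returns the distance between any two vertices of a weighted digraph. For digraphs with $m$ vertices and bounded treewidth, Chaudhuri and Zaroliagis \cite{CZ} constructed in 1995 an oracle of size $O(m)$ and query time $O(\alpha(m))$, where $\alpha$ is the inverse Ackermann function. They also obtained constant query time with slightly superlinear size. To our knowledge, it has since remained open whether linear size and constant time can be achieved together.

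Their oracle multiplies tropical matrices along the paths of a tree decomposition, using a structure that works in every semigroup \cite{AS,Cha}. At that level of generality the factor $\alpha(m)$ cannot be avoided, even when the tree is a path \cite{AS,Yao}. It has been removed in special cases: for reachability \cite{CIP}, for unweighted undirected graphs \cite{FK}, and for the minimal edge on a tree path \cite{DLW}. We remove it for arbitrary real weights.

\restate{Theorem}{\ref{thm:oracle}}{Every weighted digraph with $m$ vertices, treewidth at most $k$ and no negative cycle has an exact distance oracle of size $O(k^3m)$ and query time $O(k^5)$.}

\noindent
For fixed $k$ both bounds are optimal. Such bounds hold for every optimization query expressible in monadic second-order logic, for instance the distance between two vertices after a fixed number of failures (Corollary~\ref{cor:mso}).

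Our method comes from the proof by Izhakian and Merlet \cite{IM} that tropical matrices satisfy semigroup identities, which builds on an idea of Shitov \cite{Shi}. That proof separates two cases. In a product of full rank, optimal walks change course only a few times. A product of lower rank splits as $PQ$ through a smaller dimension, and regrouping consecutive factors as $QP$ allows an induction on the size. In \cite{IM} the drop in rank is obtained for powers of one matrix. We need the dichotomy for products of unrelated matrices, along all branches of a tree at once. It gives the following statement, in which subtraction is what takes us outside the semigroup model.

\restate{Theorem}{\ref{thm:signed}}{Let the edges of a rooted forest carry $n\times n$ tropical matrices. One can attach at most $4n^3$ real numbers to each node so that every finite entry of the product along an ascending path is a signed sum of at most $7n^3$ numbers attached to that path.}

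We also extend the rank theorem of \cite{IM} from powers to arbitrary products, at the price of a larger threshold.

\restate{Theorem}{\ref{thm:collapse}}{A product of $3n^4n!$ tropical $n\times n$ matrices, each of tropical rank at most $r$, has factor rank at most $r$.}

\noindent
This determines the parallel complexity of tropical products. Over the integers, the iterated product of matrices of fixed size is complete for $\mathsf{GapNC}^1$ \cite{CMTV}, and whether it lies in $\NC$ is an old open question. Over $\T$, a balanced tree of multiplications gives $\mathsf{AC}^1$. Tropical automata were examined from this point of view in \cite{AM,AKM}, and tropical branching programs of bounded width in \cite{KMS}. We know of no earlier $\NC$ bound, even for a fixed weighted automaton.

\restate{Theorem}{\ref{thm:circuits}}{For fixed $n$, the product of a sequence of $n\times n$ tropical matrices with integer entries, written in binary, is computable in uniform $\NC$. The problem is $\NC$-hard for $n\ge5$ and lies in uniform $\TC$ for $n\le4$.}

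Several ingredients have precedents. Counting the places where consistent shortest paths merge and separate is a tool from distance preservers \cite{CE}. Induction by removal of shortest paths is used for bounded pathwidth in \cite{AFGN}. For finite monoids, decompositions of bounded depth are due to Simon \cite{Sim}, and to Colcombet \cite{Col} for trees, and they lead to constant-time queries \cite{KS}. Our top-down marking is in the spirit of \cite{Col}, but the monoids here are infinite.

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:ranks} relates the rank of a product to the shape of its optimal walks. Section~\ref{sec:oracles} constructs the oracle, and Section~\ref{sec:circuits} the circuits.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tropical matrices}

Write $[n]=\{1,\dots,n\}$, and let $\M_n$ be the monoid of $n\times n$ matrices over $\T$ with product $(AB)_{i,j}=\max_l(A_{i,l}+B_{l,j})$. Its identity $I$ has $0$ on the diagonal and $-\infty$ elsewhere. An empty maximum is $-\infty$, so inner dimension $0$ is allowed in products of rectangular matrices.

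\begin{definition}
Let $A\in\M_n$.
\begin{enumerate}
\item[(i)] The \textbf{weight} of a permutation $\pi\in\Sym_n$ is $\sum_iA_{i,\pi(i)}$, and $\per(A)$ is the largest such weight.
\item[(ii)] $A$ is \textbf{nonsingular} if $\per(A)$ is finite and is attained by a single permutation, denoted by $\tau_A$. Otherwise $A$ is \textbf{singular}.
\item[(iii)] The \textbf{tropical rank} $\trrk(A)$ is the largest size of a nonsingular square submatrix.
\item[(iv)] The \textbf{factor rank} $\frk(A)$ is the least $r$ such that $A$ is the product of an $n\times r$ matrix and an $r\times n$ matrix.
\end{enumerate}
\end{definition}

\begin{theorem}[{see \cite[\S1.2]{IM}}]\label{thm:per}
If $A,B\in\M_n$ and $AB$ is nonsingular, then so are $A$ and $B$. In that case $\per(AB)=\per(A)+\per(B)$ and $\tau_{AB}=\tau_B\circ\tau_A$.
\end{theorem}

Shitov's regrouping will be used in the form
\begin{equation}\label{eq:regroup}
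(P_1Q_1)(P_2Q_2)\cdots(P_rQ_r)=P_1\,(Q_1P_2)\cdots(Q_{r-1}P_r)\,Q_r .
\end{equation}

\subsection{Forests and walks}

A \textbf{matrix forest} of dimension $n$ is a rooted forest with a matrix $A_v\in\M_n$ for each non-root node $v$. The parent of $v$ is $p(v)$. If $a$ is an ancestor of $u$, or $a=u$, then $[u,a]$ denotes the path from $u$ up to $a$, ends included. We put
\[
A[u,u]=I,\qquad A[u,a]=A_u\,A[p(u),a]\quad(u\ne a).
\]
A sequence $A_0,\dots,A_{L-1}$ is the case of nodes $0,\dots,L$ with $p(s)=s+1$. There $A[s,t]=A_s\cdots A_{t-1}$, and the passage from $s$ to $s+1$ is called \textbf{step} $s$.

A \textbf{state} is a pair $(v,i)$ with $v$ a node and $i\in[n]$. An arc of weight $(A_v)_{i,j}$ leads from $(v,i)$ to $(p(v),j)$ whenever this entry is finite. A \textbf{walk over} $[u,a]$ follows such arcs, with one state over each node of $[u,a]$. The largest weight of a walk from $(u,i)$ to $(a,j)$ is $A[u,a]_{i,j}$, and walks attaining it are \textbf{optimal}. Among these, the one whose sequence of indices is lexicographically least is \textbf{canonical}.

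\begin{lemma}\label{lem:canon}
Subwalks of canonical walks are canonical. Two canonical walks that share two states coincide between them. Both claims remain true if only walks inside a prescribed set of states are allowed.
\end{lemma}

\begin{proof}
Replacing a noncanonical subwalk by the canonical one makes the whole walk either heavier, or equally heavy and lexicographically smaller. This proves the first claim. The second follows because the canonical walk between two states is unique. The replacement respects any prescribed set of states.
\end{proof}

We say that $[u,a]$ is \textbf{pinched} to $U\subseteq[n]$ at a node $v\in[u,a]$ if
\begin{equation}\label{eq:pinch}
A[u,a]=PQ,
\end{equation}
where $P$ consists of the columns of $A[u,v]$ indexed by $U$, and $Q$ of the rows of $A[v,a]$ indexed by $U$. Equivalently, each finite entry of $A[u,a]$ is attained by a walk through $\{v\}\times U$. In this case $\frk(A[u,a])\le|U|$, and the path is also pinched to every superset of $U$.

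\subsection{Data structures}

For inputs with $m$ nodes we use a word RAM with words of at least $\log_2m$ bits. A cell holds a word or an element of $\T$, and weights are added, subtracted and compared in constant time. The size of a structure is its number of cells. Every weight that we store is the weight of a walk in a matrix forest, so integer weights of $O(1)$ words need no further assumption.

Lowest common ancestors, and the ancestor of a node at a given depth, can be found in constant time after linear preprocessing \cite{HT,BF}. We also use the following theorem.

\begin{theorem}[{\cite{AS,Cha}, see also \cite{CZ}}]\label{thm:AS}
Let the edges of a rooted forest with $m$ nodes be labelled in a semigroup. With $O(m\log^*m)$ multiplications and other operations, one can store $O(m\log^*m)$ elements and words so that the product along any ascending path is obtained with $O(1)$ multiplications and $O(1)$ additional time.
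\end{theorem}

\subsection{Circuits}

Uniform means DLOGTIME-uniform. Let $\TC[\Sym_n]$ be the class of functions computed by uniform circuits of constant depth and polynomial size, built from Boolean gates, majority gates, and gates that multiply a sequence of elements of $\Sym_n$. It is closed under composition.

We use the following standard facts \cite{Bar,BIS}. The sum and the maximum of a list of binary integers are computable in $\TC$, and so is the list of the marked items of a given list. For fixed $n$ we have $\TC[\Sym_n]\subseteq\NC$. For $n\le4$ the group $\Sym_n$ is solvable, and $\TC[\Sym_n]=\TC$. For $n\ge5$ the word problem of $\Sym_n$ is $\NC$-hard.

\section{Ranks of long products}\label{sec:ranks}

\subsection{Full paths}

The first form of the dichotomy needs only canonical walks.

\begin{definition}
A path $[u,z]$ of a matrix forest is \textbf{full} if every state over it lies on some canonical walk over $[u,z]$.
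\end{definition}

\begin{lemma}\label{lem:full}
Let $[u,z]$ be a path in a matrix forest of dimension $n\ge1$.
\begin{enumerate}
\item[(i)] If $[u,z]$ is not full, then it is pinched to a set of $n-1$ indices.
\item[(ii)] If $[u,z]$ is full, then every canonical walk $\omega$ over a subpath consists of at most $n^2$ subwalks of canonical walks over $[u,z]$, consecutive ones being joined by single arcs.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): If all canonical walks over $[u,z]$ miss $(v,i)$, take $U=[n]\setminus\{i\}$ at $v$.

(ii): Choose a canonical walk $\gamma$ over $[u,z]$ through the first state of $\omega$. By Lemma~\ref{lem:canon}, $\omega$ follows $\gamma$ up to their last common state. Take this part of $\omega$ as the first subwalk, traverse the next arc of $\omega$ if there is one, and repeat. No $\gamma$ is chosen twice, since $\omega$ never meets it again. There are at most $n^2$ canonical walks over $[u,z]$.
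\end{proof}

\subsection{Singular and nonsingular products}

A circuit has no time to find canonical walks first, so it needs a form of the dichotomy that can be read from the individual factors. This subsection is used only in Section~\ref{sec:circuits}.

Given $A_0,\dots,A_{L-1}\in\M_n$, let $\pi_s$ be the lexicographically first permutation attaining $\per(A_s)$. The \textbf{lanes} are the $n$ disjoint sequences of states $(s,i_s)$ with $i_{s+1}=\pi_s(i_s)$ for all $s$. A walk \textbf{jumps} at a step if it changes lane there. Let $J[s,t]_{i,j}$ be the largest weight of a walk from $(s,i)$ to $(t,j)$ with at most $n-1$ jumps. The next lemma adapts the argument on $1$-cyclic walks in \cite[\S3]{IM}.

\begin{lemma}\label{lem:jumps}
If $A[s,t]$ is nonsingular, then $J[s,t]=A[s,t]$.
\end{lemma}

\begin{proof}
Let $s\le s'<t'\le t$. By Theorem~\ref{thm:per}, $A[s',t']$ is nonsingular, its optimal permutation is $\pi_{t'-1}\circ\dots\circ\pi_{s'}$, and its permanent is the total weight of the lanes over $[s',t']$. Each entry on this permutation is at least the weight of the corresponding lane, and the two finite totals agree. Hence every lane is an optimal walk over $[s',t']$.

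Take an optimal walk over $[s,t]$ with as few jumps as possible. If it left a lane and later returned to it, staying on that lane would save jumps and lose no weight. So each jump leads to a new lane, and there are at most $n-1$ jumps.
\end{proof}

For powers of a matrix, \cite[\S2]{IM} uses a cycle that is at least as heavy as its loops to route all walks around one node. When the factors differ, we spread a cycle over several steps and average over its rotations.

\begin{theorem}\label{thm:collapse}
Let $N=3n^4n!$, and let $A_0,\dots,A_{N-1}\in\M_n$ have tropical rank at most $r$. Then $[0,N]$ is pinched to a set of at most $r$ indices. In particular, $\frk(A_0\cdots A_{N-1})\le r$.
\end{theorem}

\begin{proof}
Let $H$ be an inclusion-minimal set of states such that each finite entry of $A[0,N]$ is attained by a walk inside $H$. Let $\Gamma$ be the set of walks over $[0,N]$ that are canonical inside $H$. Then $|\Gamma|\le n^2$, and $\Gamma$ attains every finite entry.

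By Lemma~\ref{lem:canon}, the nodes at which two members of $\Gamma$ agree form an interval. So they merge or separate at no more than two steps, and fewer than $n^4$ steps are of this kind for some pair. Divide $[0,N]$ into $n^4$ intervals of $3\,n!$ steps. One of them, say $[a,b]$, contains no such step. Over $[a,b]$ any two members of $\Gamma$ are therefore equal or disjoint. Let $\lambda_1,\dots,\lambda_k$ be their distinct restrictions, and let $\lambda_c(s)$ be the index of $\lambda_c$ at node $s$. If $k\le r$, we pinch at $a$. Assume that $k>r$.

For $a\le s<b$, the $k\times k$ matrix with entries $(A_s)_{\lambda_c(s),\lambda_{c'}(s+1)}$ is singular and has a finite diagonal. Hence some permutation other than the identity is at least as heavy as the diagonal. One of its cycles of length at least $2$, say $\theta_s$, is then at least as heavy as the diagonal entries on its support.

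There are $k!/(\ell\,(k-\ell)!)$ cycles of length $\ell$ on $[k]$, and
\[
\sum_{\ell=2}^k(\ell-1)\frac{k!}{\ell\,(k-\ell)!}<3\,k!\le b-a .
\]
So some cycle $\theta$, of length $\ell$, occurs as $\theta_s$ at $\ell$ steps $s_1<\dots<s_\ell$.

For $c$ in the support of $\theta$, define a walk $\omega_c$ over $[a,b]$ as follows. It starts on $\lambda_c$. At each of the steps $s_1,\dots,s_\ell$ it moves from its current $\lambda_{c'}$ to $\lambda_{\theta(c')}$, and at the other steps it follows its current $\lambda_{c'}$. Since $\theta^\ell$ is the identity, $\omega_c$ ends on $\lambda_c$.

At every node the $\ell$ walks $\omega_c$ occupy the same states as the $\ell$ walks $\lambda_c$. The two families use the same arcs, except at $s_1,\dots,s_\ell$, where the first uses the arcs of $\theta$ and the second those of the diagonal. Thus the total weight of the $\omega_c$ is at least that of the $\lambda_c$. Fix $c$ for which $\omega_c$ is at least as heavy as $\lambda_c$.

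In every member of $\Gamma$ containing $\lambda_c$, replace $\lambda_c$ by $\omega_c$. The resulting walks lie in $H$ and still attain all finite entries. None of them visits the state $(s_1+1,\lambda_c(s_1+1))$ of $H$, which contradicts the minimality of $H$.
\end{proof}

\section{Distance oracles}\label{sec:oracles}

A \textbf{signed sum} of numbers is an expression $\pm x_1\pm\dots\pm x_c$. Repetitions are allowed, and the empty sum is $0$.

\begin{theorem}\label{thm:signed}
In a matrix forest of dimension $n$, one can attach at most $4n^3$ real numbers to each node so that every finite entry of every $A[u,a]$ is a signed sum of at most $7n^3$ numbers attached to nodes of $[u,a]$.
\end{theorem}

\begin{proof}
We use induction on $n$. For $n=0$ there are no entries, so let $n\ge1$.

Mark nodes from the top down. Every root is marked. For a non-root $v$, let $\up(v)$ be its nearest marked proper ancestor, put $D_v=A[v,\up(v)]$, and mark $v$ exactly when $[v,\up(v)]$ is not full. For each marked non-root $v$, Lemma~\ref{lem:full}(i) gives a factorization $D_v=P_vQ_v$ of inner dimension $n-1$.

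Define a matrix forest $F'$ of dimension $n-1$ on the marked non-roots. If $\up(v)$ is a root of the given forest, then $v$ is a root of $F'$. Otherwise the parent of $v$ in $F'$ is $\up(v)$, and its matrix is
\[
A'_v=Q_vP_{\up(v)} .
\]
Attach to $v$ the finite entries of those of $A_v,D_v,P_v,Q_v$ that are defined. If $v$ belongs to $F'$, attach also the numbers given by the induction hypothesis. This makes at most $4n^2+4(n-1)^3\le4n^3$ numbers. Now fix a path $[u,a]$.

\smallskip\noindent\textbf{Case I:} $[u,a]$ contains no marked node.

All its nodes $v$ have the same $\up(v)=z$, and $[u,z]$ is full. Apply Lemma~\ref{lem:full}(ii) to the canonical walk attaining the given entry. Consider one of the resulting subwalks, say from $(v,i)$ to $(v',j)$. It lies on a canonical walk $\gamma$ ending at some $(z,l)$. The parts of $\gamma$ from $(v,i)$ and from $(v',j)$ to its end are optimal, so the subwalk has weight
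\[
(D_v)_{i,l}-(D_{v'})_{j,l}.
\]
The weight of a joining arc is an entry of some $A_v$ with $v\in[u,a]$. Thus $3n^2$ terms suffice.

\smallskip\noindent\textbf{Case II:} $[u,a]$ contains the marked nodes $v_1,\dots,v_r$, in ascending order, with $r\ge1$.

We have $A[u,a]=A[u,v_1]\,A[v_1,v_r]\,A[v_r,a]$. The first factor is $I$ or $D_u$. The third is $I$ or $A_{v_r}A[p(v_r),a]$, and Case~I applies to $[p(v_r),a]$. The second is $I$ if $r=1$. If $r\ge2$, then $\up(v_q)=v_{q+1}$ for $q<r$, and \eqref{eq:regroup} gives
\[
A[v_1,v_r]=D_{v_1}\cdots D_{v_{r-1}}=P_{v_1}\,A'[v_1,v_{r-1}]\,Q_{v_{r-1}},
\]
where the middle product is taken in $F'$.

A finite entry of a tropical product is the ordinary sum of one finite entry from each factor. The factors $D_u,P_{v_1},Q_{v_{r-1}},A_{v_r}$ contribute one term each. Case~I contributes at most $3n^2$ terms, and the induction hypothesis at most $7(n-1)^3$. All these terms are attached to $[u,a]$, and
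\[
4+3n^2+7(n-1)^3\le7n^3 .\qedhere
\]
\end{proof}

The proof is constructive, since canonical walks are found by dynamic programming. In a forest with $m$ nodes and height $h\ge1$, the attached numbers and the signed sums for all paths are computed in time $m(nh)^{O(1)}$.

A query must still determine which terms to add. On short paths this information fits in a few words, and long paths can be left to Theorem~\ref{thm:AS} on a sparse set of nodes.

\begin{theorem}\label{thm:paths}
A matrix forest of dimension $n\ge1$ with $m\ge2$ nodes has a data structure of size $O(n^3m)$ that returns any $A[u,a]$ in time $O(n^5)$. It can be built in time $m(n\log^*m)^{O(1)}$.
\end{theorem}

\begin{proof}
Put $\mu=\log^*m$. If $n\ge\mu$, Theorem~\ref{thm:AS} already gives size $O(n^2\mu m)=O(n^3m)$ and query time $O(n^3)$. Assume that $n<\mu$.

Choose a residue modulo $\mu$ such that at most $m/\mu$ nodes have depth in this class, and call these nodes \emph{stations}. Join each station to its ancestor $\mu$ levels higher, if there is one, and label the new edge by the product along the path between them. Apply Theorem~\ref{thm:AS} to this forest of stations. It takes $O(n^2m)$ cells.

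Next, split each station of the original forest into two copies. One keeps the parent and the matrix, and the other keeps the children. The resulting matrix forest $F_0$ has at most $2m$ nodes and height at most $\mu$. Store at each of its nodes the numbers of Theorem~\ref{thm:signed}, using $O(n^3m)$ cells in total.

For each node $u$ of $F_0$, store also a table indexed by a distance $\delta\le\mu$ and by $i,j\in[n]$. It describes the entry $(i,j)$ of the product from $u$ to its ancestor at distance $\delta$, either as $-\infty$ or as a list of at most $7n^3$ terms. A term is specified by its sign, the distance from $u$ to the node holding it, and its position at that node. With fields of fixed width, the table of $u$ occupies
\[
O\big(\mu\,n^5\log(\mu n)\big)=O(\mu^7)=O(\log m)
\]
bits, that is, $O(1)$ words. A term is retrieved in constant time by reading its fields and making one ancestor query. Hence any product along a path of $F_0$ is obtained in time $O(n^5)$.

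A path $[u,a]$ without stations lies in $F_0$. Any other path splits at its first and last stations into a path of $F_0$, a path of the forest of stations, and another path of $F_0$, some of which may be trivial. These stations are found from the depths of $u$ and $a$ by ancestor queries. Multiplying the three products takes time $O(n^3)$.

The bound on the construction time follows from the comment after Theorem~\ref{thm:signed}, with $h\le\mu$.
\end{proof}

Recall that a tree decomposition of a digraph is a tree whose nodes carry sets of vertices, called \emph{bags}. The two ends of every arc share a bag, and the bags containing any given vertex form a nonempty subtree. The width is the largest size of a bag minus one. We may assume that the bags are nonempty and are no more numerous than the vertices.

We now have everything needed for the oracle.

\begin{theorem}\label{thm:oracle}
Let $G$ be a digraph with $m\ge2$ vertices, real arc lengths, no negative cycle, and treewidth at most $k$, where $k\ge1$. Then $G$ has an exact distance oracle of size $O(k^3m)$ and query time $O(k^5)$. Given a tree decomposition of width $k$ with $O(m)$ bags, the oracle can be built in time $m(k\log^*m)^{O(1)}$.
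\end{theorem}

\begin{proof}
The reduction to path products follows \cite{CZ}. Root the decomposition. For each vertex $x$, add a new leaf with bag $\{x\}$ below some bag containing $x$. Put $n=k+1$, and list the bag of each node $v$ as $x_1(v),\dots,x_n(v)$, with repetitions if necessary. Writing $d$ for the distance in $G$, define
\[
(A_v)_{i,j}=-d\big(x_i(v),x_j(p(v))\big).
\]
These distances between adjacent bags are computed in time $k^{O(1)}m$ by one upward and one downward pass \cite{CZ}.

Suppose that a node $v$ lies on the tree path between a bag containing $x$ and a bag containing $y$. Then every walk from $x$ to $y$ in $G$ meets the bag of $v$. Together with the triangle inequality, this gives
\begin{equation}\label{eq:sep}
d(x,y)=\min_{l\in[n]}\big(d(x,x_l(v))+d(x_l(v),y)\big).
\end{equation}
Induction on the length of $[u,a]$, using \eqref{eq:sep} with $v=p(u)$, shows that
\[
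A[u,a]_{i,j}=-d\big(x_i(u),x_j(a)\big)\qquad\text{for }u\ne a .
\]

Build the structure of Theorem~\ref{thm:paths} for this matrix forest, and a second one for the digraph with all arcs reversed. Given $x\ne y$, let $v$ be the lowest common ancestor of their leaves. One query to the first structure gives all the distances $d(x,x_l(v))$, and one query to the second gives all the distances $d(x_l(v),y)$. Then \eqref{eq:sep} gives $d(x,y)$.
\end{proof}

For fixed $k$, a suitable decomposition is found in linear time \cite{Bod}. The argument also applies to other optimization problems.

\begin{corollary}\label{cor:mso}
Fix $k$ and a monadic second-order formula $\varphi(X,y_1,\dots,y_r)$ over vertices and arcs, with $r\ge1$. Let $G$ be a digraph with $m$ vertices, no parallel arcs, treewidth at most $k$, and real weights on its vertices and arcs. There is a structure of size $O(m)$ that, given $y_1,\dots,y_r$, returns in constant time the largest weight of a set $X$ satisfying $\varphi$.
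\end{corollary}

\begin{proof}
By the standard translation \cite{ALS}, $G$ is encoded by a labelled binary tree with $O(m)$ nodes, in which each vertex and each arc has its own leaf. Moreover, $\varphi$ is decided by a fixed deterministic bottom-up automaton, with state set $[n]$, once $X$ and the $y_q$ are written on the leaves.

Let $z_v\in\T^n$ be the row vector whose $i$th entry is the largest weight of a choice of $X$ below $v$ that leads to state $i$, when no $y_q$ is written below $v$. Store these vectors. For a non-root $v$ with sibling $v'$, let $(A_v)_{i,j}$ be the maximum of $(z_{v'})_l$ over all $l$ such that states $i$ at $v$ and $l$ at $v'$ produce state $j$ at the parent. Apply Theorem~\ref{thm:paths}.

Given a query, let $z^*_v$ be the corresponding vector with the $y_q$ written in. At the leaves of the $y_q$ it is computed directly. At the fewer than $r$ nodes with some $y_q$ below each child, it is computed from the vectors of the two children. Whenever no $y_q$ lies below the sibling of $v$, we have $z^*_{p(v)}=z^*_vA_v$. Hence $O(r)$ path products give the vector at the root, the relevant nodes being located by ancestor queries. The answer is its largest entry at an accepting state.
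\end{proof}

For example, negate the arc lengths, and let $\varphi$ say that $X$ is the arc set of a simple path from $y_1$ to $y_2$ avoiding $y_3,\dots,y_r$. This gives exact distances under $r-2$ failures, in linear size and constant time.

\begin{remark}
The size and the query time in Theorem~\ref{thm:oracle} are optimal for fixed $k$, but the construction time is slightly superlinear, and we do not claim that it can be made linear. For maxima on tree paths, which are entries of products of triangular $2\times2$ matrices, constant query time requires superlinear preprocessing in the comparison model \cite{Pet}.
\end{remark}

\section{Circuits for tropical products}\label{sec:circuits}

In this section $n$ is fixed, and all finite entries are integers written in binary. The marking in Theorem~\ref{thm:signed} is sequential, so we first find a parallel way to cut a sequence into singular blocks.

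\begin{lemma}\label{lem:blocks}
Let $n\ge2$. Given $A_0,\dots,A_{L-1}\in\M_n$, one can compute in $\TC[\Sym_n]$ singular matrices $B_1,\dots,B_q$, with $0\le q\le L$, and a matrix $R$ such that
\[
A_0\cdots A_{L-1}=B_1\cdots B_qR .
\]
\end{lemma}

\begin{proof}
Padding with identity matrices, assume that $L=2^h$ with $h\ge1$. The construction will give $q\le 2^{h-1}$, which is at most the original length.

Compute the permutations $\pi_s$ and all their prefix products. This gives the lanes. A walk with at most $n-1$ jumps is specified by its jump steps and by the lanes that it visits, so there are polynomially many such walks. The weight of each is an iterated sum. Thus all the matrices $J[s,t]$ are computable in $\TC[\Sym_n]$.

Call $[s,t]$ \emph{tame} if $J[s,r+1]=J[s,r]\,A_r$ for all $s\le r<t$. This can be tested in parallel, and it implies $A[s,t]=J[s,t]$. Single steps are tame because $n\ge2$. If $A[s,t]$ is nonsingular, then so are its prefixes, by Theorem~\ref{thm:per}, and $[s,t]$ is tame by Lemma~\ref{lem:jumps}.

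Call a dyadic interval \emph{good} if it and all its dyadic subintervals are tame. The maximal good dyadic intervals, called \emph{pieces}, partition the steps, and their products are known. Call a dyadic interval \emph{critical} if it is not good but both its halves are. Critical intervals share no steps, and each consists of two pieces. They are not tame, so their products are singular.

Cut $[0,L]$ at the right ends of the critical intervals. Let $B_1,\dots,B_q$ be the products over the blocks that end with a critical interval, and let $R$ be the product over the remaining block, which may be empty. The $B_i$ are singular by Theorem~\ref{thm:per}.

We claim that a block has at most $2h+2$ pieces. This is clear if $[0,L]$ is good. Otherwise, a block consists of a run of pieces outside all critical intervals, followed by at most two more pieces. Let $K$ be a piece in this run, and let $K'$ be its dyadic sibling. Since the parent of $K$ is neither good nor critical, $K'$ is not good, so it contains a critical interval.

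If $K'$ is to the right of $K$, the run ends before this critical interval. All later pieces of the run are then proper subintervals of $K'$, and so are shorter than $K$. Hence the pieces of the run whose siblings are on the right have distinct lengths, and there are at most $h$ of them. The same holds on the left, which proves the claim.

An entry of the product over a block is thus a maximum, over at most $n^{2h+1}=L^{O(1)}$ sequences of intermediate indices, of sums of at most $2h+2$ known numbers. This is a $\TC$ computation.
\end{proof}

\begin{theorem}\label{thm:circuits}
For fixed $n$, the product of a sequence of matrices in $\M_n$ is computable in $\TC[\Sym_n]$. Consequently it is computable in uniform $\NC$, and in uniform $\TC$ if $n\le4$. For $n\ge5$ the problem is $\NC$-hard.
\end{theorem}

\begin{proof}
We use induction on $n$. The case $n=1$ is iterated addition.

For $n\ge2$, apply Lemma~\ref{lem:blocks}. Put $N=3n^4n!$ and $r=\lfloor q/N\rfloor$. Divide $B_1,\dots,B_{rN}$ into $r$ consecutive groups of $N$ matrices, and let $R'$ be the product of the remaining $B_i$ and $R$. It has a bounded number of factors, so it can be computed directly. If $r=0$, we are done.

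Each $B_i$ has tropical rank at most $n-1$. By Theorem~\ref{thm:collapse}, each group is pinched to a set of $n-1$ indices at one of its $N+1$ nodes. Test \eqref{eq:pinch} for the $(N+1)n$ possibilities, and take the first that succeeds. This writes the product of the $g$th group as $P_gQ_g$, with inner dimension $n-1$. By \eqref{eq:regroup}, the required product is
\[
P_1\,(Q_1P_2)\cdots(Q_{r-1}P_r)\,Q_rR' .
\]

The matrices in parentheses lie in $\M_{n-1}$. Their finite entries are weights of walks in the original sequence, so they have polynomially many bits. Pad their list with identity matrices to length $L$, and multiply it by the induction hypothesis. Since $\Sym_{n-1}$ embeds in $\Sym_n$, the whole computation is in $\TC[\Sym_n]$.

For hardness, observe that tropical permutation matrices form a copy of $\Sym_n$.
\end{proof}

An optimal walk can be recovered within the same bounds. Choose $c$ with $2^c\ge n$, and replace each finite $(A_s)_{i,j}$ by
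\[
2^{cL}(A_s)_{i,j}+2^{cs}(j-1).
\]
Along any walk the second terms add up to less than $2^{cL}$. So an optimal walk for the new weights is optimal for the old ones, and its indices can be read from its new weight modulo $2^{cL}$.

\begin{corollary}
Every function computed by a max-plus or min-plus weighted automaton with integer weights is in uniform $\NC$. The same holds for copyless cost register automata over these semirings.
\end{corollary}

\begin{proof}
The value of a weighted automaton on a word is the product of the matrices of its letters, multiplied on the two sides by fixed vectors. Negating the weights exchanges minimum and maximum. Every copyless cost register automaton over these semirings is equivalent to a weighted automaton \cite{MR}.
\end{proof}

\end{document}
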